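# Finitely many multipliers detect power, Chebyshev and Lattès maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor conjectured, and Ji and Xie proved, that a rational map with only integer multipliers is a power, Chebyshev or flexible Lattès map. We show that it suffices to inspect the cycles of period at most a constant depending only on the degree $d$. A uniform period bound also holds for multipliers of bounded algebraic degree, provided that the fixed-point multipliers are integral at one given prime $p>d$. In one-parameter families, no integrality is needed for multipliers in a number field of bounded degree. In particular, Huguin's bounded-period theorem on unicritical polynomials extends from $\mathbb Q$ to every number field.

## 1. Introduction

Throughout, $f$ is a rational map of degree $d\ge2$, $f^n$ is its $n$th iterate, and "period" means exact period. We call $f$ *exceptional* if it is conjugate to $z^{\pm d}$ or $\pm T_d$, or is a Lattès map. Flexible Lattès maps are as in [Mi]. PCF means postcritically finite.

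### Known results

Huguin [H1] proved that a unicritical polynomial with rational multipliers is a power or Chebyshev map, and that periods $\le4$ suffice. He also treated symmetric cubic polynomials with integer multipliers (periods $\le3$), and quadratic rational maps with multipliers in an imaginary quadratic ring of integers (periods $\le5$, [H2]).

For general $f$, each of the following conditions is known to force $f$ to be exceptional.

- All multipliers lie in an imaginary quadratic ring of integers (Ji–Xie [JX1]; see also [BGHR]).
- All multipliers lie in a number field (Huguin [H3]).
- For each multiplier $\lambda$, some power of $|\lambda|$ lies in a fixed number field (Ji–Xie–Zhang [JXZ]).
- For each multiplier $\lambda$, some power of $|\lambda|$ has bounded degree over a fixed finitely generated field (G.-R. Zhang [Zh]).

These general theorems all use cycles of arbitrarily large period. To my knowledge, a bound on the periods was known only in the cases of [H1, H2]. Noetherianity alone does not give one, because rationality of a multiplier is not a Zariski closed condition.

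### New results

**Theorem A.** *Let $d\ge2$ and $D\ge1$, and let $p>d$ be prime. There is $N=N(d,D,p)$ such that $f\in\mathbb C(z)$ of degree $d$ is exceptional whenever*

1. *each multiplier of a cycle of period $\le N$ has degree $\le D$ over $\mathbb Q$, and*
2. *the multipliers at the fixed points are integral over $\mathbb Z_{(p)}$.*

*The same holds with $\mathbb Z_{(p)}$ replaced by any finitely generated ring $R\subset\mathbb C$, with $\mathbb Q$ replaced by its fraction field, and with $N=N(d,D,R)$.*

A map with algebraic multipliers satisfies (2) for almost all $p$, so Theorem A contains the theorem of [H3]. It also gives a uniform form of Milnor's conjecture.

**Corollary 1.** *There is $N(d)$ such that a rational map of degree $d$ with integer multipliers at all cycles of period $\le N(d)$ is a power, Chebyshev or flexible Lattès map.*

Theorem A comes from a local statement.

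**Theorem B.** *Let $p>d$ and let $E/\mathbb Q_p$ be finite. There are an integer $N$ and a finite Galois-stable set $\mathcal E$ of conjugacy classes of PCF maps over $\overline{\mathbb Q}$ with the following property. Let $f\in\overline{\mathbb Q}_p(z)$ have degree $d$. Suppose that its multipliers of period $\le N$ lie in $E$, and that its fixed-point multipliers lie in $\mathcal O_E$. Then $f$ is a flexible Lattès map or its class lies in $\mathcal E$.*

For non-PCF maps this covers infinite algebraic extensions. For example, their multipliers cannot all lie in $\mathbb Q(\sqrt2,\sqrt3,\sqrt5,\dots)$.

In one-parameter families we can remove the integrality hypothesis.

**Theorem C.** *Let $(f_t)_{t\in C}$ be an algebraic family of degree $d$ maps over a curve, defined over a number field, and let $D\geq1$. There is $N$ such that, for $t\in C(\mathbb C)$, the map $f_t$ is exceptional whenever its multipliers of period $\le N$ all lie in one number field of degree $\le D$.*

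**Corollary 2.** *For each $D$ there is $N_D$ such that a unicritical polynomial, of any degree, is a power or Chebyshev map whenever its multipliers of period $\le N_D$ lie in one number field of degree $\le D$.*

The theorem of [H1] is the case $D=1$.

Finally, multipliers of small degree are very rare among the roughly $d^n/n$ cycles of period $n$.

**Theorem D.** *If $f\in\overline{\mathbb Q}(z)$ is not PCF and $D\ge1$, then at most $\exp(O(\sqrt n))$ cycles of period $n$ have a multiplier of degree $\le D$ over $\mathbb Q$.*

The bounds $N$ are not explicit. I do not prove Theorem A without (2) on the whole moduli space, and I do not treat the absolute values $|\lambda|$.

### Method

We count the periodic points whose multiplier is shared by more than $2d-2$ cycles. A non-PCF map over $\overline{\mathbb Q}$ has only $O(n^2)$ such points of period $n$ (§3). The hypothesis of Theorem B forces exponentially many, uniformly in $f$ (§4). Having many such points is a Zariski closed condition, so Noetherianity now applies (§5).

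## 2. Crowded points

For a fixed point $x$ of $f^n$, let $\lambda_n(x)$ be the multiplier of $f^n$ at $x$. Put
$$M_n(f;T)=\prod_{f^n(x)=x}\bigl(T-\lambda_n(x)\bigr),$$
where the $d^n+1$ fixed points are counted with multiplicity. The coefficients of $M_n$ are conjugation-invariant regular functions, defined over $\mathbb Q$, on the variety $\mathrm{Rat}_d$ of degree $d$ maps [Si, §4.5]. We use McMullen's theorem [Mc, Corollary 2.3] in the following standard form.

**(M)** *There are $N_0=N_0(d)$ and $B=B(d)$ such that, apart from flexible Lattès maps, at most $B$ conjugacy classes of degree $d$ have prescribed $M_1,\dots,M_{N_0}$.*

This also holds over $\overline{\mathbb Q}_p$, which is isomorphic to $\mathbb C$.

**Definition.** A fixed point $x$ of $f^n$ is *$n$-crowded* if $\lambda_n(x)=1$, or if $\lambda_n(x)$ is a root of $M_n$ of multiplicity greater than $(2d-2)n$. Let $r_n(f)$ be the number of $n$-crowded points, counted with multiplicity.

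A fixed point of $f^n$ that is not $n$-crowded is simple.

**Lemma 3.**

(a) *For each $t$, the set $\{r_n\ge t\}\subset\mathrm{Rat}_d$ is Zariski closed, conjugation-invariant and defined over $\mathbb Q$.*

(b) *Let $f$ be defined over a field $E$ of characteristic $0$. If $x$ has period $n$, is not $n$-crowded, and has $\lambda_n(x)\in E$, then the stabilizer of its cycle in $\mathrm{Gal}(\overline E/E)$ has index at most $2d-2$.*

*Proof.* (a) Consider the points of $\mathbb A^{d^n+1}$ having at least $t$ coordinates that either equal $1$ or occur more than $(2d-2)n$ times. They form a finite union of affine subspaces over $\mathbb Q$. Its image under the finite morphism from roots to coefficients is closed. The set $\{r_n\geq t\}$ is the preimage of this image under $f\mapsto M_n(f;T)$.

(b) At most $2d-2$ cycles of period $n$ have this multiplier, and the Galois group permutes them. ∎

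## 3. Non-PCF maps have few crowded points

**Proposition 4.** *If $f\in\overline{\mathbb Q}(z)$ is not PCF, then $r_n(f)=O(n^2)$.*

Step 1 uses the link between critical points and $v$-adically attracting cycles, which is also exploited in [BIJL, JXZ]. Step 3 uses the regularized energy method of Favre and Rivera-Letelier [FRL].

*Proof.* After a conjugation, choose a number field $k$ containing the coefficients of $f$ and a critical point $c\ne\infty$ with infinite orbit. Its canonical height $\hat h(c)$ is positive.

Fix a homogeneous lift $F$ of $f$ over $k$. Let $S$ be a finite set of places, containing the archimedean ones, outside which $F$ has integral coefficients, unit resultant and separable reduction $\bar f$. For each place $v$ fix an embedding $\bar k\to\mathbb C_v$. Constants below do not depend on $n$.

*Step 1. If $v\notin S$ and $x$ is $n$-crowded, then $x$ and $c$ have different reductions at $v$.*

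Suppose that $f^n(y)=y$ and $|\lambda_n(y)|_v<1$. Then $\bar y$ is a fixed point of $\bar f^n$ with multiplier $0$. It is therefore simple, so it lifts to exactly one fixed point of $f^n$. Its cycle contains one of the at most $2d-2$ critical points of $\bar f$.

Hence there are at most $(2d-2)n$ such points $y$, and none is $n$-crowded. Since $\bar x=\bar c$ would imply $|\lambda_n(x)|_v<1$, the claim follows.

*Step 2. There are $\beta>0$ and a finite Galois-stable set $\Sigma\ni\infty$ such that, for all $n$,*
$$|x-c|_v\ge2e^{-\beta n}\qquad(v\in S,\ f^n(x)=x,\ x\notin\Sigma).\tag{3.1}$$

Fix $v\in S$. Let $\delta$ be the chordal metric, normalized so that $\delta(z,w)\le|z-w|_v$. The map $f$ is $\Lambda$-Lipschitz for some $\Lambda\ge1$. As $c$ is critical, there are $C_0,\rho_0>0$ such that $f$ is $C_0\rho$-Lipschitz on the ball of radius $\rho$ about $c$, for all $\rho\le\rho_0$.

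Suppose that $f^n(x)=x$, and that $\rho=2\delta(x,c)$ satisfies $\rho\le\rho_0$ and $C_0\rho\Lambda^{n-1}\le\frac12$. Then $f^n$ is a $\frac12$-contraction of the closed ball of radius $\rho/2$ about $x$, which contains $c$. So the orbit of $c$ converges to the cycle of $x$.

At most one cycle has this property at $v$. Let $\Sigma$ consist of these cycles for $v\in S$, their Galois conjugates, and $\infty$. Then (3.1) holds for large $\beta$.

*Step 3. The energy estimate.*

Let $X$ be the set of $n$-crowded points outside $\Sigma$, and let $s=|X|$. The set $X$ is Galois-stable.

The multiple fixed points of $f^n$ have total multiplicity at most $(4d-4)n$. Indeed, a parabolic cycle with $j$ cycles of petals contributes at most $2jn$, and each cycle of petals attracts a critical point. It therefore suffices to show $s=O(n^2)$. Assume $s>0$.

Define
$$u_v(z)=\lim_{j\to\infty}\frac{\log\|F^j(z,1)\|_v}{d^j}-\frac{\log|\mathrm{Res}\,F|_v}{2d(d-1)},$$
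$$\Gamma_v(z,w)=-\log|z-w|_v+u_v(z)+u_v(w).$$
Then $\Gamma_v$ is the normalized Arakelov–Green function of the equilibrium measure $\mu_v$ [BR, §10.2]. Put $\omega_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$.

For $0<\varepsilon<1$, let $[x]_\varepsilon$ be the uniform probability measure on the circle $|z-x|_v=\varepsilon$ if $v$ is archimedean. Otherwise, let it be the Dirac mass at the Berkovich point of the disc $|z-x|_v\le\varepsilon$, and extend $|z-w|_v$ by the Hsia kernel. We use four standard facts.

- **(P1)** For $v\notin S$ we have $u_v=\log^+|\cdot|_v$. For a finite Galois-stable set $Y\subset\bar k$,
$$\sum_v\omega_v\sum_{y\in Y}u_v(y)=\sum_{y\in Y}\hat h(y).$$
- **(P2)** There is $\alpha>0$ such that $\int u_v\,d[x]_\varepsilon=u_v(x)+O(\varepsilon^\alpha)$ for $v\in S$, uniformly in $x$. This follows from Hölder continuity of the dynamical potential [FRL, §6].
- **(P3)** The form $I_v(\nu,\nu')=\iint\Gamma_v\,d\nu\,d\nu'$ is positive semidefinite on the span of the $[x]_\varepsilon$. It is the mutual energy of $\nu-\nu(\mathbb P^1)\mu_v$ and $\nu'-\nu'(\mathbb P^1)\mu_v$ [FRL, Propositions 2.6 and 4.5].
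- **(P4)** We have $\iint\log|z-w|_v\,d[x]_\varepsilon\,d[y]_\varepsilon\ge\log\max(|x-y|_v,\varepsilon)$, with equality if $|x-y|_v\ge2\varepsilon$.

Take $\varepsilon=e^{-\beta n}$. At each $v\in S$ put $\nu=s^{-1}\sum_{x\in X}[x]_\varepsilon$ and $\eta=[c]_\varepsilon$. Write $I=\sum_{v\in S}\omega_vI_v$.

For every place $v$ put
$$J_v=-\frac1{s^2}\sum_{x\ne y\in X}\log|x-y|_v+\frac2s\sum_{x\in X}u_v(x).$$
By (P1) and the product formula, $\sum_v\omega_vJ_v=0$. For $v\notin S$, the ultrametric inequality gives $J_v\ge0$. Thus $\sum_{v\in S}\omega_vJ_v\le0$.

By (P2) and (P4), $I_v(\nu,\nu)\le J_v+\beta n/s+O(\varepsilon^\alpha)$ and $I_v(\eta,\eta)\le\beta n+O(1)$. Hence
$$I(\nu,\nu)=O(n/s+\varepsilon^\alpha),\qquad I(\eta,\eta)=O(n).$$

By Step 1, $\Gamma_v(x,c)=0$ for $x\in X$ and $v\notin S$. So (3.1), (P2) and (P4), followed by (P1) and the product formula, give
$$I(\nu,\eta)=\frac1s\sum_{\text{all }v}\omega_v\sum_{x\in X}\Gamma_v(x,c)+O(\varepsilon^\alpha)=\hat h(c)+O(\varepsilon^\alpha).$$
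By (P3) and the Cauchy–Schwarz inequality,
$$\hat h(c)^2=O\bigl(n^2/s+ne^{-\alpha\beta n}\bigr).$$
Since $\hat h(c)>0$, we get $s=O(n^2)$. ∎

## 4. Multipliers in a local field force many crowded points

Fix $p>d$ and a finite extension $E/\mathbb Q_p$. Let $L$ be the compositum of all extensions of $E$ of degree at most $2d$. It is finite over $E$. Let $\mathbb F_q$ be its residue field. Normalize the valuation on $\overline{\mathbb Q}_p$ by $\operatorname{ord}(L^\times)=\mathbb Z$, and put $\kappa=\operatorname{ord}p$.

Write $f\in E(z)$ as $[P:Q]$, where $P,Q$ are forms of degree $d$ over $\mathcal O_E$ whose reductions are not both zero. Write $(\bar P,\bar Q)=H\cdot(P_0,Q_0)$ with $P_0,Q_0$ coprime. The *reduction* of $f$ is $g=[P_0:Q_0]$, and the zeros of $H$ are the *holes*. A nonconstant reduction is separable, since $p>d$.

We will use the following consequence of Lemma 3(b).

**(∗)** *If $x$ has period $m$, is not $m$-crowded, and has $\lambda_m(x)\in E$, then its cycle is $\mathrm{Gal}(\overline{\mathbb Q}_p/L)$-stable, and $[L(x):L]$ divides $m$.*

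For the last assertion, write $\sigma(x)=f^{k(\sigma)}(x)$. Then $\sigma\mapsto k(\sigma)$ is a homomorphism to $\mathbb Z/m\mathbb Z$ whose kernel is the stabilizer of $x$.

**Lemma 5.** *Let $g\in\mathbb F_q(z)$ be separable of degree $e$, with $2\le e\le d$. Let $\mathcal A_n$ be the set of fixed points $a\in\mathbb P^1(\overline{\mathbb F}_q)$ of $g^n$ such that $a^q$ lies in the cycle of $a$. Then $|\mathcal A_n|\le6n(qd)^{\sqrt n}$.*

*Proof.* If $a^q=g^k(a)$, then $a^{q^j}=g^{jk}(a)$ for all $j\geq1$. By Dirichlet's approximation theorem, there are $1\le j\le\sqrt n$ and $|i|\le\sqrt n$ with $jk\equiv i\pmod n$. So $a$ solves
$$z^{q^j}=g^i(z)\quad(i\ge0),\qquad\text{or}\qquad g^{|i|}(z^{q^j})=z\quad(i<0).$$
In both equations the left side is inseparable and the right side is separable. Each therefore has at most $2(qd)^{\sqrt n}$ solutions. There are at most $3n$ pairs $(i,j)$. ∎

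The cycles of $g$ may have high multiplicity, so Lemma 5 is not enough by itself. We handle this using points of period $pn$. The quotient series $G$ below is familiar from Lubin's proof of Sen's theorem [Lu].

**Proposition 6.** *There is $n_0=n_0(d,E)$ such that the following holds for every prime $n\ge n_0$. If $f\in E(z)$ has degree $d$, its reduction has degree at least $2$, and $M_n$ and $M_{pn}$ split over $E$, then*
$$r_n(f)+r_{pn}(f)\ge2^{n-1}.$$

*Proof.* Let $g$ be the reduction and $e$ its degree. Let $n>q+1$ be prime.

*The cycles of $g$.* By the choice of $L$, the holes and the fixed points of $g$ lie in $\mathbb P^1(\mathbb F_q)$. This set is forward invariant and has fewer than $n$ elements. So the set $\Pi$ of points of period $n$ of $g$ is disjoint from it.

A fixed point of $g$ has the same multiplicity for $g^n$ as for $g$. Indeed, if its multiplier $\mu\in\mathbb F_q$ is not $1$, then $\mu^n\ne1$. If instead $g(w)=w+bw^m+\cdots$ locally, with $b\ne0$, then $g^n(w)=w+nbw^m+\cdots$, and $p\nmid n$.

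Writing $m_a$ for the multiplicity of $a$ as a fixed point of $g^n$, we obtain
$$\sum_{a\in\Pi}m_a=e^n-e\ge2^n-2.$$

*Lifting.* Let $U_a$ be the residue disc of $a\in\Pi$. The cycle of $a$ avoids $\infty$ and the holes. So $f^n$ is given on $U_a$ by an integral power series, which reduces to the expansion of $g^n$ at $a$.

By Weierstrass preparation, $f^n$ has exactly $m_a$ fixed points in $U_a$, counted with multiplicity. All have period $n$. For a simple one $x$, differentiating the Weierstrass factorization of $f^n(z)-z$ gives
$$\operatorname{ord}(\lambda_n(x)-1)=\sum_{x'\ne x}\operatorname{ord}(x'-x),\tag{4.1}$$
where $x'$ runs over the others, with multiplicity.

Let $t_a$ be the number of these points that are not $n$-crowded. Let $b_a$ be the number of $pn$-crowded points in $U_a$, counted with multiplicity. Then
$$\sum_{a\in\Pi}t_a\ge2^n-2-r_n(f),\qquad\sum_{a\in\Pi}b_a\le r_{pn}(f).\tag{4.2}$$

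Suppose that $x$ is counted by $t_a$. Applying (∗) to a lift of Frobenius gives $a\in\mathcal A_n$. Also, $[L(x):L]$ divides the prime $n$, while $a\notin\mathbb F_q$. Hence $\mathbb F_q(a)=\mathbb F_{q^n}$, and $L(x)$ is the unramified extension $L_n$ of $L$ of degree $n$.

*Claim: $t_a\le b_a+p\kappa+2$.*

We may assume $t_a\ge p\kappa+2$. Fix a point $x$ counted by $t_a$, and put $\lambda=\lambda_n(x)$. The other $t_a-1$ such points lie in $L_n\cap U_a$. So (4.1) gives $\operatorname{ord}(\lambda-1)\ge t_a-1>\kappa$.

Put
$$h(w)=f^n(x+w)-x,\qquad G(w)=\frac{h^{\circ p}(w)-w}{h(w)-w}=\sum_{i=0}^{p-1}\frac{h^{\circ i}(h(w))-h^{\circ i}(w)}{h(w)-w}.$$
Each summand is an integral power series, and $G(0)=1+\lambda+\dots+\lambda^{p-1}$. Thus $\operatorname{ord}G(0)=\kappa$.

On $\overline{\mathbb F}_q[[w]]$, the operator $\Delta\varphi=\varphi\circ\bar h-\varphi$ raises the order of vanishing by at least $m_a-1$. In characteristic $p$ we have $\bar h^{\circ p}(w)-w=\Delta^p(w)$. This series is nonzero, because $g^{pn}$ is not the identity. Hence $\bar G$ has finite order at least
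$$1+p(m_a-1)-m_a=(p-1)(m_a-1)\ge2(t_a-1).$$
So $G$ has at least $2(t_a-1)$ zeros of positive valuation, counted with multiplicity. The valuations of all its zeros in the open unit disc add up to $\kappa$.

Let $w$ be such a zero. Then $y=x+w$ is fixed by $f^{pn}$. Suppose that $y$ is not $pn$-crowded. Then it is a simple fixed point of $f^{pn}$, so $h(w)\ne w$. Since its reduction has period $n$, the point $y$ has period $pn$.

By (∗), $[L(y):L]$ divides $pn$. The residue field of $L(y)$ contains $a$, so $L(y)\supset L_n$ and $[L(y):L_n]\le p$. As $x\in L_n$, it follows that $\operatorname{ord}w\ge1/p$.

There are therefore at most $p\kappa$ zeros of this kind. Hence $b_a\ge2(t_a-1)-p\kappa\ge t_a$, which proves the claim.

*Conclusion.* We have $t_a=0$ for $a\notin\mathcal A_n$. So (4.2), the claim and Lemma 5 give
$$2^n-2\le r_n(f)+r_{pn}(f)+6n(p\kappa+2)(qd)^{\sqrt n}.$$
The last term is $o(2^n)$ and does not depend on $f$. ∎

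## 5. Proofs of Theorems B and A

We use a theorem of Rivera-Letelier [RL] (see also [BR, Chapter 10]), which says that there is always a repelling fixed point in the Berkovich line. In concrete terms:

**(R)** *A rational map of degree at least $2$ over $\mathbb C_p$ either has a fixed point in $\mathbb P^1(\mathbb C_p)$ with multiplier $|\lambda|>1$, or is conjugate to a map whose reduction has degree at least $2$.*

**Lemma 7.** *Let $p>d$ and let $E/\mathbb Q_p$ be finite. There is a finite extension $E_1/E$, depending only on $d$ and $E$, with the following property. Let $f\in\overline{\mathbb Q}_p(z)$ have degree $d$ and not be a flexible Lattès map. Suppose that $M_1,\dots,M_{N_0}\in E[T]$ and that the fixed-point multipliers are integral. Then $f$ is conjugate to a map over $E_1$ whose reduction has degree at least $2$.*

*Proof.* By (R), after conjugating over $\mathbb C_p$, the reduction $g$ has degree $e\ge2$. Let $W(f)$ be the set of points that are fixed or critical for $f$. It has fewer than $3d$ elements.

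The fixed-point form of $f$ reduces to $H$ times that of $g$. The Wronskian of $f$ reduces to $H^2$ times that of $g$. Both reductions are nonzero. So each fixed or critical point of $g$ lifts to a point of $W(f)$.

Since $e<p$, the map $g$ is tamely ramified, and so it has at least two distinct critical points. If it has exactly two, then it has a noncritical fixed point, because critical fixed points are simple and $e+1\ge3$. Thus $W(f)$ contains three points with distinct reductions.

Move these points to $0,1,\infty$ by an element of $\mathrm{PGL}_2(\mathcal O_{\mathbb C_p})$. This preserves the degree of the reduction. The total conjugacy sends three $\overline{\mathbb Q}_p$-points to $0,1,\infty$, so the resulting map $f_1$ is defined over $\overline{\mathbb Q}_p$.

Each conjugacy class contains at most $(3d)^3$ maps with $\{0,1,\infty\}\subset W$. Every Galois conjugate of $f_1$ over $E$ has this property, has the same $M_1,\dots,M_{N_0}$, and is not a flexible Lattès map. By (M), $f_1$ has at most $(3d)^3B$ Galois conjugates. Take for $E_1$ the compositum of all extensions of $E$ of degree at most $(3d)^3B$. ∎

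**Proof of Theorem B.** Let $n_0=n_0(d,E_1)$, and define
$$Z=\{f\in\mathrm{Rat}_d:\ r_n(f)+r_{pn}(f)\ge2^{n-1}\text{ for all primes }n\ge n_0\}.$$
By Lemma 3(a), $Z$ is closed, conjugation-invariant and defined over $\mathbb Q$. By Noetherianity, it is already cut out by the primes $n$ in some interval $[n_0,n_1]$. By Proposition 4, every map in $Z(\overline{\mathbb Q})$ is PCF.

Let $V$ be an irreducible component of $Z$ over $\overline{\mathbb Q}$, and let $m\ge1$. The set of roots of the polynomials $M_m(f;T)$, for $f\in V(\overline{\mathbb Q})$, is constructible in $\mathbb A^1$. It omits $\frac12,\frac13,\dots$, because every cycle of a complex PCF map is superattracting or repelling. So this set is finite, and $M_m$ is constant on $V$.

By (M), the set $\mathcal E$ of classes in $Z(\mathbb C)$ that are not flexible Lattès is therefore finite. It is stable under $\mathrm{Aut}(\mathbb C)$. Hence its members have representatives in $Z(\overline{\mathbb Q})$, and so they are PCF.

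Put $N=\max(N_0,pn_1)$. Suppose that $f$ satisfies the hypotheses and is not a flexible Lattès map. Then $M_m$ splits over $E$ for all $m\le N$. By Lemma 7 and Proposition 6, the inequalities defining $Z$ hold for all primes in $[n_0,n_1]$. Thus $f\in Z$, and its class lies in $\mathcal E$. ∎

To handle the finitely many classes in $\mathcal E$ we need a known fact. It follows from [Zh]; we include a short deduction from the argument of [H3].

**Lemma 8.** *The multipliers of a non-exceptional map $f\in\overline{\mathbb Q}(z)$ have unbounded degree over $\mathbb Q$.*

*Proof.* Let $f$ be defined over a number field $k$. Let $\mu$ be its measure of maximal entropy, and put $\mathcal L=\int\log\|f'\|\,d\mu$.

By Zdunik's theorem [Zd] and the approximation lemma in [H3, §2], there are cycles $O_j$, of distinct periods and with multipliers $\rho_j$, such that $|O_j|^{-1}\log|\rho_j|\to\chi>\mathcal L$.

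Suppose that every $\rho_j$ has degree at most $D$. Let $S_j$ be the union of the conjugates of $O_j$ over $k$, and $S_j'$ the union of its conjugates over $k(\rho_j)$. Then $|S_j'|\ge|S_j|/D$.

The sets $S_j$ equidistribute to $\mu$ [FRL]. So any weak limit of the uniform measures on $S'_j$ is an invariant probability measure bounded by $D\mu$. By ergodicity it equals $\mu$.

The average of $\log\|f'\|$ over $S_j'$ is $|O_j|^{-1}\log|\rho_j|$. Upper semicontinuity now gives $\chi\le\mathcal L$, a contradiction. ∎

**Proof of Theorem A.** In the first case, put $K=\mathbb Q$ and fix an isomorphism $\iota:\mathbb C\to\overline{\mathbb Q}_p$.

In the second case, put $K=\mathrm{Frac}\,R$. By Cassels's embedding theorem [Ca], there are a prime $p>d$ and an embedding $K\to\mathbb Q_p$ sending $R$ into $\mathbb Z_p$. Extend it to an isomorphism $\iota:\mathbb C\to\overline{\mathbb Q}_p$.

Let $E$ be the compositum of the extensions of $\mathbb Q_p$ of degree at most $D$. Take $N$ and $\mathcal E$ from Theorem B. If $f$ satisfies (1) and (2), then Theorem B applies to $\iota(f)$. So $f$ is a flexible Lattès map or its class lies in $\mathcal E$.

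An algebraic number of degree at most $D$ over $K$ has degree at most $D$ over the number field $K\cap\overline{\mathbb Q}$. By Lemma 8, each non-exceptional class in $\mathcal E$ therefore has a cycle whose multiplier has degree greater than $D$ over $K$. Enlarge $N$ beyond the periods of these finitely many cycles. ∎

**Proof of Corollary 1.** Take $D=1$ and let $p$ be the least prime greater than $d$. Each Lattès class in $\mathcal E$ is not flexible, so it has a non-integer multiplier [Mi, Lemma 5.6]. Enlarge $N$ once more. ∎

**Remark.** Two hypotheses of Theorem B cannot be dropped.

- *Integrality.* For odd $p$, the map $z^2-p^{-2}$ is not PCF. Its two inverse branches contract $p^{-1}\mathbb Z_p$ onto disjoint subsets. So all its finite periodic points, and all its multipliers, lie in $\mathbb Q_p$.
- *The condition $p>d$.* The map $f(z)=z^p+p$ is not PCF. Since $f^n(z)-z\equiv z^{p^n}-z\pmod p$, its periodic points are unramified, and Frobenius acts on them as $f$. So all its multipliers lie in $\mathbb Z_p$.

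## 6. One-parameter families

As in [DP, JX2], we use Frey's consequence of Faltings's theorem [Fr]: *a geometrically irreducible curve over a number field with infinitely many points of degree at most $D$ has geometric gonality at most $2D$.*

The next lemma adapts a familiar use of Castelnuovo's inequality for Galois covers; compare [Po].

**Lemma 9.** *Let $Y$ be a smooth projective geometrically irreducible curve over a number field $k'$, of geometric gonality at most $\gamma$. The order of any finite group $G$ of $k'$-automorphisms of $Y$ is bounded in terms of $\gamma$ and $[k':\mathbb Q]$.*

*Proof.* Let $F_0\subset\overline{\mathbb Q}(Y)$ be the field generated by all nonconstant functions of degree at most $\gamma$. It has index at most $\gamma$.

Start with one such function and adjoin the others one at a time. Each proper enlargement at least halves the index, so there are at most $\log_2\gamma$ of them. By Castelnuovo's inequality, each takes the genus from $g$ to at most $\gamma g+(\gamma-1)^2$. So the genus of $F_0$ is bounded in terms of $\gamma$.

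The field $F_0$ is stable under $G$ and under $\mathrm{Gal}(\overline{\mathbb Q}/k')$. It therefore descends to a curve $Y_0$ over $k'$, on which $G$ acts by $k'$-automorphisms with kernel of order at most $\gamma$. It remains to bound the image $G_0$.

- In genus at least $2$, use Hurwitz's bound.
- In genus $1$, a subgroup of index at most $6$ in $G_0$ embeds in the torsion of $\mathrm{Jac}(Y_0)(k')$. This is bounded in terms of $[k':\mathbb Q]$ by Merel's theorem [Me].
- In genus $0$, we have $G_0\subset\mathrm{PGL}_2(k'')$ with $[k'':k']\le2$. So $G_0$ is cyclic, dihedral or of order at most $60$. An element of order $m$ forces $\zeta_m+\zeta_m^{-1}\in k''$, which bounds $m$. ∎

**Proof of Theorem C.** By Lemma 8, we may discard finitely many algebraic parameters. So assume that $C$ is smooth, affine and geometrically irreducible over a number field $k$. Let $\mathcal T_N$ be the set of parameters satisfying the hypothesis for $N$. These sets decrease with $N$.

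Suppose first that every $M_m$ is constant on $C$. If $\mathcal T_N$ is empty for some $N$, we are done. Otherwise all multipliers of all $f_t$ have degree at most $D$, and every $f_t$ is exceptional by Theorem A.

Now suppose that some coefficient $\varphi$ of some $M_m$ is nonconstant. Let $N\ge m$ and $t\in\mathcal T_N$. Then $\varphi(t)$ lies in the field generated by the multipliers of period $\leq N$. So $t$ is algebraic. Moreover, $t$ and these multipliers together generate an extension of $k$ of degree at most $D_1=D\deg\varphi$. By Lemma 8, it suffices to show that some $\mathcal T_N$ is finite.

Let $F_N$ be the splitting field of $M_1\cdots M_N$ over $k(C)$. We claim that
$$[F_N:k(C)]\to\infty.\tag{6.1}$$
Otherwise, embed $k(C)$ in $\mathbb C$ and apply the second form of Theorem A to the generic member of the family. Here $R$ is a finitely generated ring with fraction field $k(C)$ containing the coefficients of $M_1$. The generic member would be exceptional, so its multipliers would be algebraic numbers [Mi]. This contradicts the choice of $\varphi$.

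Let $k_N$ be the constant field of $F_N$, and let $Y_N$ be its smooth projective curve over $k_N$. Adjoining the roots of $M_1\cdots M_N$ to $k[C]$ gives a curve that is finite over $C$ and birational to $Y_N$. Its points above $\mathcal T_N$ have degree at most $D_1$ over $k$.

If $\mathcal T_N$ is infinite, then $Y_N$ has infinitely many points of degree at most $D_1$ over $k$. Hence $[k_N:k]\le D_1$, and $Y_N$ has geometric gonality at most $2D_1$. Lemma 9, applied to $\mathrm{Gal}(F_N/k_N(C))$, then bounds $[F_N:k(C)]$ independently of $N$. By (6.1), $\mathcal T_N$ is finite for large $N$. ∎

**Proof of Corollary 2.** We may take $f(z)=z^d+c$ with $c\ne0$. By [H1],
$$M_1(f;T)=T(T-d)^{d-1}+(-d)^dc^{d-1}.$$
If the fixed-point multipliers lie in a number field $K$, then the trinomial
$$u^d+du^{d-1}+(-d)^dc^{d-1}$$
has $d$ nonzero roots in $K$, counted with multiplicity.

By Lenstra's theorem [Le], the number of nonzero roots of a trinomial in $K$, counted with multiplicity, is bounded in terms of $[K:\mathbb Q]$. So $d$ is bounded in terms of $D$. Apply Theorem C to the family $z^d+c$ for each of these finitely many $d$. A polynomial is never a Lattès map, so the corollary follows. ∎

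## 7. Proof of Theorem D

Choose $p>d$ and an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ for which $f$ has good reduction $g$. Choose a finite extension $E/\mathbb Q_p$ containing the coefficients of $f$ and all algebraic numbers of degree at most $D$. We use the notation of §4, but now $n$ need not be prime.

By Proposition 4, it suffices to count the points $x$ of period $n$ that are not $n$-crowded and whose multiplier $\lambda$ has degree at most $D$. By (∗), such a point satisfies $\bar x\in\mathcal A_n$ and $[L(x):L]\le n$.

Suppose that $t$ of these points lie in one residue disc. Conjugating by $1/z$ if necessary, we may assume that it is not the disc at $\infty$. Any two of the points generate an extension of $L$ of degree at most $n^2$, so $\operatorname{ord}(x-x')\ge n^{-2}$. Formula (4.1) holds here by good reduction, and gives
$$\operatorname{ord}(\lambda-1)\ge(t-1)/n^2.$$

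Let $k$ be a number field of definition of $f$. For each place $v$ of $k$, let $\Lambda_v\geq1$ be a Lipschitz constant of $f$ for the chordal metric, with $\Lambda_v=1$ for almost all $v$. Then $|\lambda|\le\Lambda_v^n$ at every place above $v$. So $\lambda$ has logarithmic height $O(n)$.

Since $\lambda\ne1$ has degree at most $D$, Liouville's inequality gives $\operatorname{ord}(\lambda-1)=O(n)$. Hence $t=O(n^3)$. By Lemma 5, the number of points in question is
$$O\bigl(n^4(qd)^{\sqrt n}\bigr)=\exp(O(\sqrt n)).\qquad∎$$
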